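# Scattering Theory in the Energy Space for Generic Hartree Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study large solutions of the Hartree equation in space dimension $n\ge5$, with no symmetry or monotonicity assumption. For a dense $G_\delta$ set of even Schwartz potentials, every finite energy solution decomposes, along a sequence of times, into a free wave and finitely many solitary waves. For a dense $G_\delta$ set of nonnegative potentials, every finite energy solution scatters. The proof shows that a weak and distant diffraction grating, added to the potential, forces a localized solution which stays away from the stationary ones to radiate.

AMS Classification: Primary 35P25. Secondary 35B40, 35Q55, 35C08.

Key words: Hartree equation, asymptotic completeness, soliton resolution, generic potentials.

## 1. Introduction.

The subject of this paper is the large time behaviour of the Hartree equation
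$$i\partial_tu=-\tfrac12\Delta u+(V\star|u|^2)u\tag{1.1}$$
in $\mathbb R^{n+1}$, where $V$ is real and even. For bounded $V$, data in $H^1$ generate global solutions which are bounded in $H^1$. Some of them approach a free wave $U(t)u_+$, where $U(t)=\exp(it\Delta/2)$. There may also be solitary waves, namely Galilean transforms of $e^{-iEt}Q$, where
$$-\tfrac12\Delta Q+(V\star|Q|^2)Q=EQ,\qquad 0\ne Q\in H^1.\tag{1.2}$$

Ginibre and Velo [6] constructed the wave operators in $H^1$ under general assumptions. They proved asymptotic completeness when $V$ is in addition radial and nonincreasing. Two questions remain when that repulsivity condition is dropped.

**(1) Scattering.** A rapidly decaying $V\ge0$ admits no solitary wave. Do all solutions scatter?

**(2) Soliton resolution.** For $V$ of arbitrary sign, do free waves and solitary waves account for the asymptotics of every solution?

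The theory of [6] was improved in [11], [7]. It was extended to the energy critical power in [10], and recently to the mass critical power without symmetry in [9]. Those results depend on the sign of a Morawetz or virial expression.

Without such a sign, Tao [16] showed for local nonlinearities and $n\ge5$ that bounded solutions split into a free wave and a part which is compact up to finitely many translations. Related decompositions are given in [15]. The difficulty, stressed in [14], [16], is to identify the localized part, which might be a breather or a more complicated object. That identification is known for some equations with special structure, for instance along a sequence of times for the energy critical wave equation [5].

We answer both questions for generic potentials when $n\ge5$, the second one along a sequence of times. Let $\mathcal V$ be either the space of real even Schwartz functions or its nonnegative cone. We prove that for $V$ in a dense $G_\delta$ subset of $\mathcal V$, every $H^1$ solution satisfies
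$$u(t_k)=U(t_k)u_++\sum_{j=1}^Je^{i\xi_j\cdot(x-x_k^j)}Q_j(x-x_k^j)+o(1)\quad\text{in }H^1\tag{1.3}$$
for some $t_k\to\infty$, where the $Q_j$ solve (1.2) and the centres $x^j_k$ separate. If $J=0$, which is always the case for $V\ge0$, the convergence holds as $t\to\infty$. Only the pair potential is varied, so that the equation is exactly (1.1).

The expectation that embedded bound states are destroyed by generic perturbations is classical, see [1] in the linear case and [13] for periodic nonlinear solutions. Here the solutions are not known to be periodic, or to depend continuously on $V$, and they can react to a perturbation so as to cancel its radiation. We therefore perturb $V$ at a large distance. The oscillations of $|u|^2$ then act on the tail of $u$ and emit waves which the core cannot cancel. A spherical grating forces the tail to decay exponentially, and a plane grating rules out every exponential rate.

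In Section 2 we reduce the problem to compact solutions (Proposition 2.1), adapting [16]. In Section 3 we study their regularity and decay. Section 4 treats the spherical grating (Proposition 4.1). Section 5 treats the plane grating (Proposition 5.1) and ends with the main result (Proposition 5.2).

We now fix some notation. Throughout, $n\ge5$ and
$$L=i\partial_t+\Delta/2,\qquad\rho=|u|^2,\qquad f(u)=f_V(u)=(V\star\rho)u.$$
We write $\langle\cdot,\cdot\rangle$ for the scalar product in $L^2$, $(g|h)=\iint g\bar h\,dx\,dt$, $a\wedge b=\min(a,b)$ and $S_r=\{|x|=r\}$. Define $p<4$ by $n/2-n/p=9/8$, let $\bar p$ be its conjugate, and set
$$X=L^2+L^p,\qquad Y=L^2\cap L^{\bar p},\qquad\mathcal Z=L^{8n/9}\cap L^\infty.$$
Then $\|U(t)\|_{Y\to X}\lesssim\langle t\rangle^{-9/8}$. By the Hölder and Young inequalities, the trilinear form associated with $f$ maps $X^3$ to $Y$. It does so also if any two factors are taken in $\mathcal Z$ instead. We write $X(r)$, etc., for norms on $|x|>r$.

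A function $u\in L^\infty(\mathbb R,L^2)$ is *nonradiating* if $U(-t)u(t)\rightharpoonup0$ as $t\to\pm\infty$. If $g=Lu$ is bounded in $L^1\cap L^2$, then $u=G^-g=G^+g$, where
$$G^\pm g(t)=\pm i\int_0^\infty U(\mp s)g(t\pm s)\,ds.$$
If $w$ is a constant plus a Schwartz function, this gives the double Duhamel formula
$$\langle u(t),wu(t)\rangle=-\int_0^\infty\!\!\int_0^\infty\langle g(t+s),U(s)wU(s')g(t-s')\rangle\,ds\,ds'.\tag{1.4}$$
The integrand is $O(\langle s+s'\rangle^{-n/2})$, hence integrable.

## 2. Reduction to compact solutions.

A nonzero solution is *compact* if $\{u(t,\cdot+x(t)):t\in\mathbb R\}$ is precompact in $H^1$ for some function $x(t)$. Such a solution is nonradiating, and $|x(t)-x(s)|\lesssim\langle t-s\rangle$.

**Lemma 2.1.** *Let $u$ be an $H^1$ solution. Then $U(-t)u(t)$ has a weak limit $u_+$ as $t\to\infty$. Every sequence $t_k\to\infty$ has a subsequence such that, for all $s$,*
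$$u(t_k+s)=U(t_k+s)u_++\sum_{j=1}^Jv_j(s,\cdot-x_k^j)+o(1)\quad\text{in }H^1.\tag{2.1}$$
*Here the $v_j$ are nonzero nonradiating solutions, $J\lesssim\|u\|_2^2$, and $|x_k^i-x_k^j|\to\infty$ for $i\ne j$. If $u$ is nonradiating, this holds for arbitrary sequences $t_k$.*

**Proof.** Since $f(u)$ is bounded in $L^1$, for Schwartz $\varphi$ and $S'/S>1$ we have
$$|\langle\varphi(\cdot-y),U(-S)u(t+S)-U(-S')u(t+S')\rangle|\lesssim|S|^{1-n/2}$$
uniformly in $t,y$. This gives $u_+$.

The flow is weakly continuous, so weak limits of $u(t_k+\cdot,x_k+\cdot)$ are solutions. They are nonradiating. To see this, let $S'\to\infty$, or take $S'=-t_k$, and note that all translates of $U(t_k)u_+$ and $U(t_k)u(0)$ tend weakly to zero. For nonradiating $u$, let $S'\to\pm\infty$.

By (1.4), a nonradiating solution satisfies $\|v\|_2\lesssim\|v\|_2^3$. The successive extraction of nonzero weak limits therefore stops after $J\lesssim\|u\|_2^2$ steps. For each $s$ the remainder tends to zero in $L^r$, $2<r<2n/(n-2)$. Hence $f(u(t_k+s))$ is the sum of the translated $f(v_j(s))$, up to $o(1)$ in $L^1\cap L^2$. By local smoothing [4], the same holds for the gradients, in $L^2_{loc}$ with respect to $s$.

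The difference $d(t)=u(t)-U(t)u_+$ has the two expressions
$$d(t)=G^+f(u)(t)=U(t)(u(0)-u_+)-i\int_0^tU(t-s)f(u(s))\,ds.$$
Take their scalar product in $H^1$. The term containing $u(0)-u_+$ tends to zero. In the double integral, dominated convergence applies and the terms involving two different centres vanish in the limit. By (1.4), $\|d(t_k+s)\|_{H^1}^2\to\sum_j\|v_j(s)\|_{H^1}^2$. With weak convergence, this proves (2.1). □

**Proposition 2.1.** *Choose (2.1) with $J$ maximal. Then every $v_j$ is compact. For any sequence $s_l$, suitable space translates of the $v_j(s_l+\cdot)$ converge along a subsequence to another family occurring in (2.1).*

**Proof.** Apply Lemma 2.1 to each $v_j(s_l)$. Each produces at least one profile. If $k(l)$ increases fast enough, all these profiles occur in the decomposition of $u(t_{k(l)}+s_l)$. By maximality each $v_j$ produces exactly one. □

## 3. Properties of compact solutions.

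We call *Hermite potential* an even real polynomial times $e^{-|x|^2}$. Hermite potentials and compactly supported potentials are both dense in $\mathcal V$. For the cone, take $V\ge0$ with compact support, approximate $(V+\epsilon e^{-|x|^2})^{1/2}$ by Hermite functions, and square.

The next lemma uses complex dilations, in the spirit of [3]. Let $\Gamma_s=e^{sZ}$ be a one parameter group of translations or of rotations, or the group of dilations $\Gamma_sg=g(e^s\cdot)$.

**Lemma 3.1.** *Let $u$ be a compact solution.*

*(1) $u\in L^\infty(\mathbb R,H^k)$ for all $k$.*

*(2) If $x(t)=0$, then $Z^ju\in L^\infty(\mathbb R,X)$ for all $j$. The bound depends only on $j$, on a compact subset of $L^2$ containing the orbit, and on finitely many seminorms of $V$. If $V$ is a Hermite potential, $\Gamma_su$ extends holomorphically to a strip around the real axis.*

**Proof.** We begin with (2). Let $X_\theta$ consist of the $v\in L^\infty(\mathbb R,X)$ for which $\Gamma_sv$ extends holomorphically to $|\mathrm{Im}\,s|<\theta$, with norm $\sup_{t,|y|<\theta}\|\Gamma_{iy}v(t)\|_X$. Define $Y_\theta$ likewise.

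We first construct $G:Y_\theta\to X_\theta$, bounded uniformly for small $\theta\ge0$, with $Gf(u)=u$. For translations and rotations take $G=G^-$. For dilations, $G_s^\pm=\Gamma_sG^\pm\Gamma_{-s}$ is obtained by replacing $\Delta$ by $e^{-2s}\Delta$. Thus $G_s^-$ extends boundedly to small $\mathrm{Im}\,s\ge0$, and $G_s^+$ to small $\mathrm{Im}\,s\le0$. Put
$$\mathcal C(s)=\frac1{2\pi i}\int_{\mathbb R}\frac{e^{-(s'-s)^2}}{s'-s}\,\Gamma_{s'}\,ds'.$$
These are truncated Cauchy transforms in $\log|x|$. They are uniformly bounded on $X$ for small $s$, and their strong boundary values satisfy $\mathcal C(i0)-\mathcal C(-i0)=1$. Define
$$G=G^--\mathcal C(i0)(G^--G^+)=G^+-\mathcal C(-i0)(G^--G^+).$$
The first expression continues $\Gamma_sGg$ upwards as $G_s^-\Gamma_sg-\mathcal C(s)(G^--G^+)g$. The second continues it downwards. This gives the required bound.

Next, let $\zeta\in C_0^\infty$. The values $G^\pm_{iy}(\zeta g)(t)$, for $g$ bounded in $L^\infty(\mathbb R,Y)$, lie in a fixed compact subset of $X$. Indeed large times contribute little. On a bounded time interval, frequencies of size $\Lambda$ contribute $O(\Lambda^{-1/2})$ in $L^2$, since the $TT^*$ kernel is $O(\langle\Lambda(s-s')\rangle^{-2})$ by nonstationary phase. Bounded frequencies give a bounded set of Schwartz functions. The operators $\mathcal C(iy)$ preserve this compactness.

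Let $K=e^{-|x|^2/b^2}e^{\Delta/b^2}$ and $V_\theta=\int\varphi(s)\Gamma_{\theta s}V\,ds$. Here $\varphi$ is a polynomial times a Gaussian, with integral one and $k$ vanishing moments. For Hermite potentials take $V_\theta=V$. Consider
$$v\mapsto(1-K)Gf_{V_\theta}(Ku+v)$$
on the ball of radius $\epsilon$ in $X_\theta$. For $b$ large and then $\theta$ small, $\Gamma_{iy}Ku$ and $\Gamma_{iy}V_\theta$ are as close as we wish to $u$ and $V$. Up to small errors, $f(u)$ and the values of $f'(u)$ are supported in a fixed ball, and $\Gamma_{iy}(1-K)\Gamma_{-iy}$ is small on the resulting compact set. For small $\epsilon$ the map is therefore a contraction of the ball. Call its fixed point $v_\theta$.

The same holds for $\theta=0$, with fixed point $(1-K)u$. Consequently $u_\theta=Ku+v_\theta$ is bounded in $X_\theta$, and
$$\|u-u_\theta\|_{L^\infty X}\lesssim\|V-V_\theta\|_{L^1\cap L^\infty}\lesssim\theta^k.$$
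For Hermite potentials $u=u_\theta$. In general, the three lines theorem gives $\|Z^j(u_\theta-u_{\theta/2})\|\lesssim\theta^{k/2-j}$, and dyadic summation proves (2).

For translations the argument applies to any compact solution, with $K$ and $\zeta$ centred at $x(t)$. All derivatives of $f(u)$ are then bounded in $L^1\cap L^2$, and (1.4) gives (1). □

**Lemma 3.2.** *A compact solution with zero momentum has $x(t)$ bounded, and $\langle x\rangle^{1/4}u\in L^\infty(\mathbb R,L^2)$.*

**Proof.** Suppose $|x(t)-x(s)|\lesssim\langle t-s\rangle^a$, which is true for $a=1$. Let $m_R=1\wedge|x-x(t)|^2/R^2$ and $\mu(R)=\sup_t\int m_R\rho$. With $\sigma=s+s'$, the kernel of $U(s)wU(s')$ is the kernel of $U(\sigma)$ multiplied by
$$(U(ss'/\sigma)w)(z),\qquad z=(s'x+sy)/\sigma.$$
In (1.4) take $t=0$ and $x(0)=0$, and put $r=|x-x(s)|+|y-x(-s')|$. For $\sigma\ge1$ we have $|z|+|x-y|\lesssim\sigma^a+r$. For $\sigma\le1$ we use the fact that $U(s)$ commutes with the weight $m_R^{1/2}$ up to $O(1/R)$ from $H^1$ to $L^2$.

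For $w=1-e^{-|x|^2/R^2}$ we have $|U(\tau)w(z)|\lesssim1\wedge(\tau+|z|^2)/R^2$. Hence
$$\mu(R)\lesssim R^{-2}+\sup_t\big(\|m_Rf\|_1+\|m_R^{1/2}f\|_2^2\big)+\int_1^\infty\sigma^{-3/2}\Big(1\wedge\frac{\sigma+\sigma^{2a}}{R^2}\Big)d\sigma.$$
Since $f$ is cubic and $u$ is small outside a large ball, the middle term is at most $\epsilon\mu(R)+C_\epsilon R^{-2}$. Thus $\mu(R)\lesssim R^{-\beta}$ with $\beta=1\wedge(2a)^{-1}$.

Let $\varphi\in C_0^\infty$ be even and equal to one for $|x|\le3$, and set $c_R(t)=\int x\varphi(x/R)\rho$. While $|x(t)|\le2R$, we have $c_R=\|u\|_2^2x(t)+o(R)$. Since the momentum vanishes, $c_R'=\mathrm{Im}\langle u,w\nabla u\rangle$, where $w=\nabla(x\varphi(x/R))-1$ vanishes within distance $R$ of $x(t)$. A bound $c_R'=O(R^{-b})$ therefore improves $a$ to $1/(1+b)$.

By interpolation with Lemma 3.1, any $b<\beta$ is allowed. Iterating, we reach any $a>1/2$. The norm of $f(u)$ in $W^{1,1}\cap H^2$ at distance greater than $r$ from $x(t)$ is then $O(r^{-7/5})$.

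Now estimate $c_R'$ by (1.4), decomposing dyadically in $r$ and placing the gradient either on $f$ or on the kernel. The region $\sigma\le1$ contributes $O(R^{-2})$. Up to logarithms, the rest is bounded by
$$\sum_r r^{-7/5}\int_1^\infty\sigma^{-3/2}\Big(1\wedge\frac{\sigma^{2a}+r^2}{R^2}\Big)\Big(1\wedge\Big(\frac{\sigma^a+r}\sigma+\frac1R\Big)\Big)d\sigma\lesssim R^{-7/5}$$
for $a$ near $1/2$. We may thus take $b=4/3$, $a=3/7$ and $\beta=1$.

Finally, the odd weight $w=x\varphi(x/R)$ satisfies $|U(\tau)w(z)|\lesssim|z|$. Since $3/7<1/2$, (1.4) gives $\int w(x-x(t))\rho=O(1)$, uniformly in $t$ and $R$. This integral is $c_R(t)-\|u\|_2^2x(t)+o(1)$ as $R\to\infty$, while $c_R(t)-c_R(0)\to0$. Hence $x(t)$ is bounded. □

**Definition 3.1.** $\mathcal S_N(V)$ is the set of solutions such that, for all $t$,
$$\|u(t)\|_{H^1}+\|\langle x\rangle^{1/4}u(t)\|_2\le N,\qquad\sup_{|s|\le N}\|\rho(t+s)-\rho(t)\|_1\ge1/N.$$

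These solutions are nonradiating, and compact by Lemma 2.1. The set $\mathcal S_N(V)$ is invariant under time translations. If $V_k\to V$ in $L^1\cap L^\infty$ and $u_k\in\mathcal S_N(V_k)$, a subsequence converges to an element of $\mathcal S_N(V)$, in $L^2$ and locally uniformly in time. We refer to this as *compactness of the class*. In particular
$$\mathcal B_N=\{V\in\mathcal V:\mathcal S_N(V)\ne\emptyset\}$$
is closed. Our aim is to show that it has no interior.

Rotations and dilations span the tangent space away from the origin. Lemma 3.1, elliptic regularity on dyadic annuli, interpolation with the weighted $L^2$ bound, and the equation yield
$$|\partial_{t,x}^\alpha u|\lesssim\langle x\rangle^{-n/2-|\alpha|},\qquad|\partial_{t,x}^\alpha\rho|+|\partial^\alpha_{t,x}(V\star\rho)|\lesssim\langle x\rangle^{-n-|\alpha|}\tag{3.1}$$
on $\mathcal S_N(V)$. Up to any fixed order, these bounds are locally uniform in $V$.

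For $T\ge1$ and a Banach space $\mathcal E$, define the window norm
$$[\![g]\!]_{\mathcal E}^2=\sup_{t_0}\frac1{2T}\int\frac{\|g(t)\|_{\mathcal E}^2}{\cosh^2((t-t_0)/T)}\,dt.$$
It is translation invariant and dominated by the supremum norm. The exponential weights in the next lemma are used as in [8].

**Lemma 3.3.** *Let $u\in\mathcal S_N(V)$ and $\nu(R)=\sup_t\|u(t)\|_{H^1(R<|x|<R+1)}$. The following hold for large $R$, locally uniformly in $V$.*

*(1) $\sup_t\|u\|_{L^2(|x|>R)}\lesssim R^n\nu(R)$. The same is true with window norms on both sides.*

*(2) If $\lambda>0$ and $R^ne^{\lambda(R+1)}\nu(R)\le1$, then*
$$\|u(t)\|_{L^2(B(x,1))}\le Ce^{C\lambda}e^{-\lambda(|x|\wedge R)}.\tag{3.2}$$

**Proof.** For (1), apply (1.4) to $\zeta u$, where $\zeta$ increases from zero to one on $R<|x|<R+1$. The term $(V\star\rho)\zeta u$ is absorbed by (3.1).

For (2), conjugate $L$ by $e^{\lambda x_1}$. The resulting propagator is $e^{i\lambda^2t/2}e^{\lambda t\xi_1}U(t)$. Integrate from the past when $\xi_1<0$ and from the future when $\xi_1>0$. Poisson and Hilbert transforms are bounded on $X$, so we obtain an inverse $G_\lambda$ of $L$ with
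$$\|e^{\lambda x_1}G_\lambda g\|_{L^\infty X}\le C\|e^{\lambda x_1}g\|_{L^\infty Y},\tag{3.3}$$
uniformly in $\lambda$. Solutions are unique in this weighted space, since a bounded homogeneous solution of the conjugated equation has spectrum in $\xi_1=0$.

Apply (3.3) to $u$ cut off to $r_0<|x|<R+1$, with $r_0$ so large that the potential is absorbed. The two commutators contribute $Ce^{C\lambda}$ and $CR^ne^{\lambda(R+1)}\nu(R)$. Varying the direction and using (1) gives (3.2). □

We define the *rate* $\kappa(u)$ as the supremum of the $\lambda$ for which $e^{\lambda|x|}\|u(t)\|_{L^2(B(x,1))}$ is bounded. Letting $R\to\infty$ shows that (3.2) holds with $R=\infty$ for all finite $\lambda\le\kappa(u)$. Hence $\kappa(V)=\max_{\mathcal S_N(V)}\kappa(u)$ is attained and upper semicontinuous. A solution with infinite rate has compact support. By Lemma 3.1, $\kappa(V)$ is therefore finite for Hermite potentials.

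The radiation emitted by a grating is governed by the space time Fourier transform of $\rho$ near the characteristic paraboloid. For $\hat\varphi\in C_0^\infty(\mathbb R^n\setminus0)$, set
$$D_j(\varphi)=(\rho\,|\,t^jU(t)\varphi).$$
The space integral is rapidly decreasing in $t$, as one sees by moving powers of $\Delta$ onto $\rho$ and using (3.1). We regard $D_j$ as a distribution acting on $\hat\varphi$.

**Lemma 3.4.** *Let $V$ be a Hermite potential and $u\in\mathcal S_N(V)$. Then some $D_j$ is nonzero, and each $D_j$ has rotation invariant support.*

**Proof.** The function $\langle\Gamma_s\rho(t),U(t)\varphi\rangle$ extends analytically to a strip, where it is polynomially bounded in $t$. It is rapidly decreasing for real $s$, and therefore near the real axis by the two constants theorem. Thus $(\Gamma_s\rho\,|\,t^jU(t)\varphi)$ is real analytic in $s$. For rotations, this gives the second assertion.

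For dilations and $j=0$, the derivatives at $s=0$ are combinations of the $D_i$. If they all vanish, $\hat\rho$ vanishes on every paraboloid $\tau=c|\xi|^2$ with $c\ne0$, $\xi\ne0$, both signs being covered because $\rho$ is real. Then $\rho$ is independent of time, contrary to Definition 3.1. □

## 4. Rigidity I. Exponential decay.

This section proves the following result.

**Proposition 4.1.** *If $\mathcal B_N$ has an interior point, it contains a nonempty open set on which $\kappa(V)\ge\kappa_0>0$.*

We place a grating on $S_R$ and assume that $u$ is not exponentially small there. We show that $u$ varies slowly near $S_R$ (Lemmas 4.2 and 4.3), that the grating then radiates (Lemma 4.4), and that the rest of the nonlinearity cannot cancel this radiation (Lemma 4.5).

**Choice of the grating.** Let $\mathcal S^m(V)$ be the closed subset of $\mathcal S_N(V)$ where $D_j=0$ for $j<m$. By Lemma 3.4 and compactness of the class, $\mathcal S^m$ is empty for large $m$ near any Hermite potential. Work near such a potential in the interior of $\mathcal B_N$, and take the largest $m$ for which $\{\mathcal S^m\ne\emptyset\}$ has interior there. We obtain an open set $\mathcal O$ on which $\mathcal S^m\ne\emptyset=\mathcal S^{m+1}$. We shall shrink $\mathcal O$ finitely many times.

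For $|\omega|=1$, $0\ne\xi'\perp\omega$ and $\alpha\in C_0^\infty(\mathbb R\setminus0)$, consider the plane packet
$$h_{\omega,\xi',\alpha}=\int\alpha(s)\,e^{i(\xi'+s\omega)\cdot x-it(|\xi'|^2+s^2)/2}\,ds.$$
For a polynomial $P(t,x)$, the pairing $(\rho|Ph_{\omega,\xi',\alpha})$ is defined by moving powers of $\Delta$ onto $\rho$, and is continuous in all the parameters. On $\mathcal S^m$ it vanishes when $\deg P<m$, and so does $(\rho|PU(t)\varphi)$.

If $P(x)$ is homogeneous of degree $m$, then $(\rho|PU(t)\varphi)=D_m(P(-i\nabla)\varphi)$. For a Hermite potential in $\mathcal O$, the support of $D_m$ contains a sphere. So for every $\omega$ and $P\ne0$, some plane packet gives a nonzero pairing. By compactness, each $\omega$ admits a finite list $(\xi_i',\alpha_i)$ such that
$$\sum_i|(\rho\,|\,Ph_{\omega,\xi_i',\alpha_i})|\ge c|P|\quad\text{for all }u\in\mathcal S^m(V).\tag{4.1}$$
This inequality persists under small changes of $\omega,\xi_i',\alpha_i$ and $V$. Finitely many lists therefore cover the unit sphere, for all $V$ in a smaller $\mathcal O$.

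The vectors $\xi'+s\omega$ which occur are uniformly neither tangent nor normal to the sphere. Fix $\theta<1/10$ such that the corresponding lines through $R\omega$ miss $B(0,10\theta R)$.

Cover the sphere by caps which are small compared with all these angles, using each cap once for every member of its list. Index the resulting caps by $i$. Let $\psi_i$ be a cutoff equal to one on the $i$-th cap and supported near it. Let $\varphi_i$ be $k_i$ times the geodesic distance to a suitable point, so that $|\nabla\varphi_i|=k_i$ and $\nabla\varphi_i$ is close to $\xi_i'$ on $\operatorname{supp}\psi_i$. We take the $k_i$ distinct. Let $b$ be an even bump supported in $(-1,1)$, so narrow that $\hat b\ne0$ on each $\operatorname{supp}\alpha_i$.

With $\varepsilon=R^{-A}$ and $\hat x=x/|x|$, define
$$W_i=\varepsilon\Delta^\ell\big[b(|x|-R)\psi_i(\hat x)\cos(R\varphi_i(\hat x))\big],\qquad W_0=\varepsilon\int_{S_R}e^{-|x-y|^2/(D\log R)}dS(y),$$
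$$W(x)=W_0(x)+\sum_{i\ge1}\big(W_i(x)+W_i(-x)\big).$$
The only purpose of $W_0$ is to ensure that $W\ge0$ for large $R$.

Subdivide the caps into small patches $\Sigma_l$. For a patch of the $i$-th cap, choose $a_l\in C_0^\infty$ with two properties for all $\omega\in\Sigma_l$:

* The tangential part of every $\xi\in\operatorname{supp}a_l$ is so close to $\nabla\varphi_i(\omega)$ that its modulus stays away from zero and from the other $k_{i'}$.
* The function $(-k_i^2-s^2)^\ell\,\hat b(s)\,a_l(\nabla\varphi_i(\omega)+s\omega)$ is close enough to $\alpha_i$ for (4.1) to persist.

A *probe* is the free wave with Fourier profile $a_l$, translated to $(t_0,x_0)$ with $x_0\in R\Sigma_l$. Denoting it by $h_{l,t_0,x_0}$, we set
$$\mathcal R(g)=\sum_l[\![(g\,|\,h_{l,t_0,x_0})]\!]_{L^2(R\Sigma_l)},$$
where the norms are taken in $t_0$ and $x_0$. The dispersive estimate and the Bernstein and Hölder inequalities give
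$$\mathcal R(g)\lesssim R^{9/8}[\![g]\!]_Y.\tag{4.2}$$
Moreover $\mathcal R(Lw)=0$ for nonradiating $w$.

**Conventions.** The remaining parameters are chosen in the order
$$k,\ T,\ B,\ M,\ \ell,\ \delta,\ A,\ j,\ D,\ \eta,$$
with $\delta,\eta$ small and the others large. The integer $k$ depends on $m,n$ only, and the window length $T$ is a power of $R$. After choosing $\ell$, we shrink $\mathcal O$ to a set defined by finitely many seminorms, on which (3.1) is uniform up to the order needed. In expressions $R^C$, the exponent is independent of the parameters following $T$.

Finally we take any compactly supported $V_0\in\mathcal O$ and let $R\to\infty$. Then $V=V_0+W\in\mathcal O$. Pick $u\in\mathcal S^m(V)$, and write $f_0=f_{V_0}$ and $\nu=\nu(R)$. We shall derive a contradiction from
$$\nu\ge e^{-\eta R}.\tag{4.3}$$

Let $\lambda=(R+1)^{-1}\log_+(R^{-n}\nu^{-1})\le\eta$. Then (3.2) holds and $\nu\lesssim e^{-\lambda R}\lesssim R^n\nu$. Interpolation with (3.1) gives
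$$|\partial^\alpha u|\lesssim e^{-0.9\lambda(|x|\wedge R)},\qquad\langle x\rangle^M|\Delta^\ell\rho|+\sum_{a\le2M}|\Omega^a\rho|\lesssim e^{-1.5\lambda(|x|\wedge R)},\tag{4.4}$$
where $\Omega$ is any rotation field. We write $d(x)=\big||x|-R\big|\wedge R$.

All Fourier cutoffs, including the $a_l$, are regularized as follows. We multiply the kernel by $e^{-|x|^2/R}$, and discard the exponentially small part of the symbol lying outside a small neighbourhood of the original support. The resulting symbols converge to the original ones in $C^\infty$. The associated free waves are superpositions of packets of modulus
$$(1+4t^2/R^2)^{-n/4}\exp\big(-|x-t\xi|^2/(R+4t^2/R)\big).\tag{4.5}$$
They are therefore $O(e^{-cR})$, with integrable decay in time, at distance $\gtrsim R+|t|$ from the classical rays. In particular the probes are exponentially small on $B(0,2\theta R)$. The rates $c$ do not depend on $V_0$ or $\eta$. Taking $\eta$ small makes all such errors negligible by (4.3).

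Let $P_\delta$ be such a cutoff to frequencies $|\xi|\gtrsim\delta$, with $1-P_\delta$ supported in $|\xi|\le3\delta$.

**Lemma 4.1.** *Let $\tilde u$ be nonradiating and bounded in $H^1$, and let $L\tilde u=f_0(\tilde u)+g$ with $g=O(R^C)$ in $L^1\cap L^2$. Put $q=\sup_t\|\tilde u\|^2_{\mathcal Z(\theta R/2)}$ and $\delta'=20^{-j-1}\delta$, and assume $q\le1$. Then*
$$[\![P_\delta\tilde u]\!]_{X(\theta R)}\lesssim[\![P_{\delta'}g]\!]_{Y(\theta R/2)}+q^j+e^{-cR},$$
$$[\![P_\delta f_0(\tilde u)]\!]_{Y(\theta R)}\lesssim q\,[\![P_{\delta'}g]\!]_{Y(\theta R/2)}+q^j+e^{-cR}.$$
*The same holds for supremum norms in time, and with $k$ derivatives added to all norms.*

**Proof.** Take two radii $r<r'$ which are fixed multiples of $R$, and restrict $x$, with $|x|>r'$, to a narrow cone. Split the frequencies smoothly into almost outgoing and almost incoming ones. Represent the first part by $G^+$ and the second by $G^-$. The corresponding half rays stay at distance $\gtrsim R+|s||\xi|$ from $B(0,r)$. By (4.5), sources in that ball contribute $O(e^{-cR})$. Frequencies above $e^{c'R}$, with $c'$ small, are discarded using the $H^1$ bound. Hence
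$$[\![P_\delta\tilde u]\!]_{X(r')}\lesssim[\![P_\delta L\tilde u]\!]_{Y(r)}+e^{-cR}.$$
Next, $P_\delta f_0((1-P_{\delta/20})\tilde u)$ is exponentially small. Since $V_0$ has compact support, the trilinear estimate gives
$$[\![P_\delta f_0(\tilde u)]\!]_{Y(r')}\lesssim q\,[\![P_{\delta/20}\tilde u]\!]_{X(r)}+e^{-cR}.$$
Iterate these two inequalities, with radii between $\theta R/2$ and $\theta R$. □

**Lemma 4.2.** *Let $v=(1-P_\delta)u$. For $|\alpha|\le k$,*
$$\sup_t\|\partial_x^\alpha(u-v)\|_{X(\theta R)}\lesssim\varepsilon R^C\nu,\qquad|\partial_x^\alpha v|\lesssim R^Ce^{-\lambda(|x|\wedge R)}\quad(|x|\ge2\theta R).$$

**Proof.** By (3.1) and (4.4), $q\lesssim R^{9/4-n}\wedge e^{-c\theta\lambda R}$. Thus $q^j\lesssim\varepsilon^2\nu$ for large $j$.

If $D\eta^2\le1$, then $|\partial^\alpha(W\star\rho)|\lesssim\varepsilon R^Ce^{-1.5\lambda d}$. By Lemma 3.3, $g=(W\star\rho)u$ is $O(\varepsilon R^C\nu)$ in $Y$. Lemma 4.1 gives the first bound for $\alpha=0$.

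On a ball $\mathcal D$ of radius $1/2$, the band limited function $v$ is within $e^{-R}$ of its Taylor polynomial of degree $[R]$. Markov's inequality yields
$$\|v\|_{C^k(\mathcal D)}\lesssim R^C\|v\|_{L^2(\mathcal D)}+e^{-R/2}.\tag{4.6}$$
With (3.2), this gives the second bound.

Finally apply Lemma 4.1 with $k$ derivatives. On $|x|\le R/2$, estimate $g$ by (4.4). Elsewhere write $u=v+(u-v)$. The second contribution carries the factor $\varepsilon R^C$ and is absorbed. □

Expanding $e^{i\xi\cdot x}$ in a Taylor series also shows that, on each $S_r$ with $r\le3R$, the function $v$ consists of spherical harmonics of degree $O(\delta R)$, up to $O(e^{-cR})$.

The next lemma is a logarithmic convexity argument of the type used in [2]. Put $\nu_a=[\![\nabla^au]\!]_{L^2(S_R)}$. Only orders bounded in terms of $m,n$ are needed, and $k$ is chosen larger than all of them.

**Lemma 4.3.** *With implied constants independent of $\delta$ and $V_0$,*
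$$\nu_0\ge R^{-C}\nu,\qquad R^{-1}\nu_a\lesssim\nu_{a+1}\lesssim\delta^{1/2}\nu_a.\tag{4.7}$$
*For $R/2\le r\le2R$ and $|\alpha|=a$,*
$$[\![\partial_{t,x}^\alpha u]\!]_{L^2(S_r)}\lesssim\langle r-R\rangle^Ce^{\lambda(R-r)_+}\nu_a.\tag{4.8}$$
*If $\alpha$ contains a time derivative, $\nu_a$ may be replaced by $\nu_{a+1}$.*

**Proof.** Let $\tilde\nu=[\![u]\!]_{H^1(R<|x|<R+1)}$. Take $R_2$ a large power of $R$, $R_1=R_2^3$ and $T=R_1^3$. Lemmas 3.3 and 4.2, (4.6) and the equation give
$$\nu\lesssim R^C\tilde\nu,\qquad R^{2k}[\![u]\!]^2_{H^k(R<|x|<R_1)}\lesssim R^{C_1}\tilde\nu^2,$$
with $C_1$ independent of $R_2$. Put $e=R^{C_1}\tilde\nu^2/R_2$.

Fix a window, with normalized weight $\chi(t)$, and consider
$$F(r)=r^{(n-1)/2}\chi(t)\big(R^i\nabla^iu(t,r\omega)\big)_{i\le a}\in L^2(dt\,d\omega).$$
By (3.1), on $R/2\le r\le R_1$ we have
$$F''=\mathcal AF+g,\qquad\mathcal A=r^{-2}\Lambda-2i\partial_t,\qquad\|g\|\lesssim r^{-3}\|F\|,$$
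where $\Lambda=-\Delta_\omega+(n-1)(n-3)/4\ge0$. Let $H=\|F\|^2$, $K=\|F'\|^2$ and $E=K-\langle F,\mathcal AF\rangle$. Then
$$H''=4K-2E+O(r^{-3}H),\qquad E'\ge-Cr^{-3}(HK)^{1/2}.$$

Averaging the first identity against a bump gives $r_1\sim R_1$ with $E(r_1)\le Ce/R_2^2$. Minimizing $H$ plus a quadratic function gives $r_2\sim R_2$ with $H(r_2)\lesssim e$ and $|H'(r_2)|\lesssim e/R_2$. For $r\le r_2$ it follows that
$$H''\ge4K-Cr^{-3}H-C\int_r^{r_2}(s^{-4}H+s^{-2}K)\,ds-Ce/R_2^2.$$
Integrate twice, and let $\tilde H=H+e$. We obtain $\tilde H(s)\lesssim\tilde H(r)$ for $r\le s\le r_2$, and, for $r\le2R$,
$$3\int_r^{r_2}K\le-\tilde H'(r)+CR^{-2}\tilde H(r).\tag{4.9}$$

Since $4K\ge H'^2/H$, the positive function $z=R^{-1}-\tilde H'/\tilde H$ satisfies $z'\le CR^{-2}z$ on $[R/2,2R]$. It is thus nonincreasing up to a factor $1+C/R$. We also have $\tilde H(R/2)\le R^Ce^{-\lambda R}$ and $\tilde H(R)\ge R^{-C}e^{-2\lambda R}$. Therefore
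$$\tilde H(r)\lesssim\tilde H(R)\exp\big((2\lambda+CR^{-1}\log R)(R-r)_+\big).\tag{4.10}$$

We now display the dependence on $a$. Differentiating the factor $r^{n-1}$ in $H_a$ and using (4.9) at $r=R$ gives
$$(n-1)H_a\le2(H_aH_{a+1})^{1/2}+C\tilde H_a/R.$$
Hence $2H_a(R)\le H_{a+1}(R)+Ce$.

In the other direction, $H_{a+1}\lesssim H_a+R^2K_a+\|\nabla_\omega F\|^2$. The last term is $O(\delta^2R^2H_a+e)$, by Lemma 4.2 and the bound on the degree of $v$. Average (4.9) over an interval of length $1/\delta$ ending at $R-1$. By (4.10) with $\eta\le\delta$, this gives $\int_{R-1}^RK_a\lesssim\delta\tilde H_a(R)$. Consequently
$$\tilde H_{a+1}(R)\lesssim\delta R^2\tilde H_a(R).$$

In particular $\tilde\nu^2\lesssim R^2(\nu_0^2+e)$. For $R_2$ large this implies $\nu_0\gtrsim\tilde\nu/R$ and $e=o(\nu_0^2)$. The supremum of $\tilde H_a(R)$ over windows is therefore comparable to $R^{2a}\nu_a^2$. This proves (4.7), and (4.8) for space derivatives.

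Each time derivative may be replaced by $i\Delta/2$, up to terms containing $V\star\rho$. By (3.1) and (4.7), these terms satisfy (4.8) with $R^{1-n}\nu_a\lesssim\nu_{a+1}$ in place of $\nu_a$. □

**Lemma 4.4.** *For $\delta$ small, $\mathcal R((W\star\rho)u)\gtrsim\varepsilon\nu_m$.*

**Proof.** Let $h$ be a probe belonging to the $i$-th cap. Both $|u|e^{-1.5\lambda d}$ and $|v|e^{-1.5\lambda d}$ are everywhere $O(R^C\nu)$. Since $\nu_m\ge R^{-C}\nu$, errors $O(\varepsilon R^{C-M/4}\nu)$ and $O(\varepsilon^2R^C\nu)$ are negligible.

**The other parts of $W$.** By Lemma 4.2 we may replace $u$ by $v$. In each grating, move $\Delta^\ell$ onto $\rho(z)$. By (4.4) we may restrict the convolution to $|z|\le R^{1/2}$.

The rays of $h$ miss the support of $W_i(-x)$, so that term is negligible. For $i'\ne i$, nonstationary phase shows that the translated grating consists, on each sphere, of harmonics of degree $k_{i'}R+o(R)$, up to $O(R^{-\infty})$. The probe consists of harmonics of degree close to $k_iR$. This is checked at time $t_0$ and is preserved by $U(t)$. Since $v$ has degree $O(\delta R)$, the triple product has negligible integral on each sphere.

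The same argument applies to $W_0$ in $|x|\le3R$. Indeed $W_0$ is radial, so $\Omega^a(W_0\star\rho)=W_0\star\Omega^a\rho$, and (4.4) shows that $W_0\star\rho$ has degree $o(R)$ up to a negligible error.

In $|x|\ge2R$, each derivative of $W_0\star\rho$ gains a factor $R^{-1}$. Its product with $\bar h$ and a smooth exterior cutoff therefore has negligible low frequencies, which are exponentially small in $|x|\le R$. Its pairing with $v$ is negligible as well.

**The main term.** Let
$$\Psi(t,x)=\varepsilon^{-1}\big((W_i\star\rho)\bar h\big)(t_0+t,x_0+x).$$
The rays are transversal to the cap, so (4.4) gives
$$|\Psi(t,x)|\lesssim\langle(t,x)\rangle^{-M/2}e^{-1.5\lambda d(x_0+x)}.$$
Since $u\in\mathcal S^m(V)$, $\Psi$ annihilates polynomials of degree less than $m$.

Expand $u(t_0+t,x_0+x)$ to order $m$. The region $|(t,x)|>R^{1/2}$ is negligible, both for $u$ and for its Taylor polynomial. In the remaining region, the segment from $x_0$ to $x_0+x$ penetrates $B(0,R)$ by at most $d(x_0+x)+1$. By (4.8) and the Sobolev inequality on unit balls, the remainder and the terms of order $m$ containing $t$ contribute $O(\varepsilon\nu_{m+1})$ to $\mathcal R$.

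There remains the spatial term of degree $m$. As $R\to\infty$, the grating near $x_0$ becomes plane, and $a_l$ selects one of the two exponentials in the cosine. By dominated convergence, $\Psi$ acts on homogeneous polynomials of degree $m$ as the functional in (4.1) for $u(t_0+\cdot)$, up to a factor of constant modulus and an error $o(1)$. Hence
$$\mathcal R((W\star\rho)u)\ge\varepsilon\big((c-o(1))\nu_m-C\nu_{m+1}\big),$$
with $c,C$ independent of $\delta$ and $V_0$. We conclude by (4.7). □

**Lemma 4.5.** $\mathcal R(f_0(u))=o(\varepsilon\nu_m)$.

**Proof.** By (4.2) and the localization of the probes,
$$\mathcal R(g)\lesssim R^{9/8}[\![P_\delta g]\!]_{Y(\theta R)}+e^{-cR}$$
for $g$ bounded in $L^1\cap L^2$. If $\lambda R\ge B\log R$, then $q\lesssim R^{-c\theta B}$, and Lemma 4.1 proves the assertion for large $B$.

Suppose therefore $\lambda R\le B\log R$. Then $\nu_m\ge R^{-B-C}$, and the weight in (4.8) is $O(\langle r-R\rangle^{B+C})$. We must subtract the nonradiating field attached to the grating, which may be much larger than $\varepsilon\nu_m$.

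**Division of the density.** Let $\mathcal L=L\bar L=\partial_t^2+\Delta^2/4$. For large $\ell$ there is a real $\sigma$ with
$$\Delta^\ell\rho=\mathcal L^m\sigma,\qquad|\partial^\alpha\sigma|\lesssim\langle x\rangle^{-M}\quad(|\alpha|\le10m+2).\tag{4.11}$$
For $m=0$ this is (3.1). Otherwise, the retarded fundamental solution of $\mathcal L^m$ is a combination of the operators $s^a\Delta^{a+1-2m}U(\pm s)$ with $a<m$. Apply it to the part of $\Delta^\ell\rho$ with frequencies of dyadic size $\Lambda$.

Since $D_a=0$, each integral over $s>0$ equals minus the integral over $s<0$, even after an angular cutoff. We choose the half ray on which the distance to the origin is $\gtrsim|x|+\Lambda|s|$. There (3.1) applies, and away from that ray the kernel decays rapidly in $\Lambda(|x|+\Lambda|s|)$. Half of the powers of $\Delta$ ensure summability at low frequencies, and smoothness ensures it at high frequencies. This proves (4.11).

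**The attached field.** Write $W-W_0=\varepsilon\Delta^\ell W^\flat$. Consider terms
$$\varepsilon\prod_{i=0}^{2b}(\partial_{t,x}^{\alpha_i}u^\pm)(t,x-y_i)\cdot(W^\flat\star P\mathcal L^a\sigma)(t,x-y),\qquad a+b+\sum|\alpha_i|\ge m,\tag{4.12}$$
possibly integrated in the shifts against a finite measure of compact support. Here $u^\pm$ is $u$ or $\bar u$, and $P$ is a constant coefficient differential operator. The source $((W-W_0)\star\rho)u$ is such a term, with $a=m$ and $b=0$.

If $a\ge1$, let $w'$ be obtained from (4.12) by replacing $\mathcal L^a$ by $\bar L\mathcal L^{a-1}$. Then $Lw'$ equals (4.12), plus terms with $a-1$ in place of $a$ and at least one more derivative on the product. Moreover $f_0'(u)w'$ consists of terms with indices $a-1$ and $b+1$. All these terms again have the form (4.12).

After finitely many steps we obtain nonradiating functions $w_0,w_1$, of size $O(\varepsilon R^C)$, such that $w=w_0+w_1$ satisfies
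$$Lw_0=((W-W_0)\star\rho)u+g_0,\qquad Lw_1=f_0'(u)w+g_1.$$
The remainders $g_0,g_1$ consist of terms with $a=0$, and $b\ge1$ in $g_1$. Estimate one factor by Lemma 4.3 and the others by (3.1). With (4.11) and Hölder's inequality, this gives
$$[\![g_0]\!]_Y\lesssim R^{9/8}\varepsilon\nu_m,\qquad[\![g_1]\!]_Y\lesssim R^{9/8+1-n}\varepsilon\nu_m.$$

**Conclusion.** The function $\tilde u=u-w$ solves
$$L\tilde u=f_0(\tilde u)+(W_0\star\rho)u-g_0-g_1+O(\varepsilon^2R^C).$$
The term $P_{\delta'}((W_0\star\rho)u)$ is $O(\varepsilon^2R^C)$ in $Y(\theta R/2)$. Indeed the frequencies of $W_0\star\rho$ above $\delta'/10$ are $O(R^{C-c\delta'^2D})$, which is negligible for large $D$. Those of $u$ are controlled by Lemma 4.2, applied with $\theta/4$ and $\delta'/10$.

We apply Lemma 4.1 to $\tilde u$, with $q\lesssim R^{9/4-n}$. Since $\mathcal R(f_0'(u)w)=\mathcal R(g_1)$, we obtain
$$\mathcal R(f_0(u))\le\mathcal R(f_0(\tilde u))+\mathcal R(g_1)+O(\varepsilon^2R^C)\lesssim R^{9/2-n}\varepsilon\nu_m+o(\varepsilon\nu_m).\qquad\square$$

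**Proof of Proposition 4.1.** Since $\mathcal R(f_0(u)+(W\star\rho)u)=0$, Lemmas 4.4 and 4.5 are incompatible. Thus $\nu<e^{-\eta R}$ for all large $R$, and (3.2) holds with $\lambda=\eta/2$. Compactness of the class gives $\kappa(V_0)\ge\eta/2$. As $\eta$ is independent of $V_0$, density and upper semicontinuity extend this bound to $\mathcal O$. □

## 5. Rigidity II. Asymptotic completeness.

Exponentially decaying solutions can be tested against exponentially growing free waves. This detects oscillations of $\rho$ whose frequency is too low to produce real radiation.

Write $x=(x_1,x')$ and $\mu=(|\xi'|^2-2\tau)^{1/2}$. Let $V$ have compact support, and let $u\in\mathcal S_N(V)$ satisfy $|u|\lesssim e^{-\kappa_-|x|}$. Then $|f(u)|\lesssim e^{-3\kappa_-|x|}$, and we define a distribution on $\{0<\mu<3\kappa_-\}$ by
$$\mathcal F(g)=(f(u)|h_g),\qquad h_g=\int g(\tau,\xi')\,e^{\mu x_1+i\xi'\cdot x'-i\tau t}\,d\tau\,d\xi'.$$

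**Lemma 5.1.** *Let $\kappa_-<\lambda<3\kappa_-$.*

*(1) $\mathcal F$ vanishes for $\tau>-\kappa_-^2/2$.*

*(2) The free wave $v=u-G_\lambda f(u)$ has its Fourier transform in $(t,x')$ supported in $\operatorname{supp}\mathcal F\cap\{\mu\le\lambda\}$, and $\hat v(x_1)=e^{-\mu x_1}\hat v(0)$.*

*(3) If $\mathcal F$ vanishes for $\mu<\lambda$, then $\kappa(u)\ge\lambda$.*

**Proof.** For $\mu<\kappa_-$, integration by parts gives $\mathcal F=0$. After testing in $\tau$, the distribution is analytic in $\xi'$ on a connected ball or annulus. This proves (1).

For (2), consider $(\partial_1^2-\mu^2)\hat u=2\hat f$. The solution which is $O(e^{-\lambda x_1})$ at both ends is given by the decaying Green function if $\mu>\lambda$, and by integration from $+\infty$ if $\mu^2<\lambda^2$. The same description applies to $u$, with $\kappa_-$ in place of $\lambda$. The two formulas differ by $\mu^{-1}e^{-\mu x_1}\int e^{\mu y}\hat f(y)\,dy$, which vanishes wherever $\mathcal F$ does.

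For (3), the field $x_1\partial_j-x_j\partial_1$ acts on the exponential in $h_g$ as $i\mu\partial_{\xi_j}$. The pairing of $f(u)$ with a rotated $h_g$ is therefore an analytic function of the angle which vanishes to infinite order. So the hypothesis holds in every direction. By (2) and (3.3), $u$ decays at every rate less than $\lambda$. □

For $|\omega|=1$, $\xi'\perp\omega$ and $\alpha\in C_0^\infty((1.2\kappa,1.8\kappa))$, with $\gamma(s)=(|\xi'|^2-s^2+\kappa^2)/2>0$ on $\operatorname{supp}\alpha$, define
$$I(u)=\iint\rho(t,x)\int\alpha(s)\,e^{i\gamma(s)t+(s-\kappa)\omega\cdot x-i\xi'\cdot x}\,ds\,dx\,dt.$$

**Lemma 5.2.** *If $u\in\mathcal S_N(V)$ has rate $\kappa\in(0,\infty)$, then $I(u)\ne0$ for some $\omega,\xi',\alpha$.*

**Proof.** Otherwise, for each $s$ and each choice of directions, the distribution $\gamma\mapsto\hat\rho(\gamma,\zeta)$ vanishes on $\gamma>0$, where $\zeta=\xi'+i(s-\kappa)\omega$ and $|\xi'|^2=2\gamma+s^2-\kappa^2$. Now
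$$\zeta\cdot\zeta=2\gamma+2\kappa(s-\kappa)>0,$$
so $\zeta$ is obtained from a real vector by a rotation through an imaginary angle. Expand in Fourier series with respect to rotations in the plane of $\xi',\omega$. The imaginary rotation multiplies each coefficient by a smooth nonzero function of $\gamma$.

Thus $\hat\rho(\gamma,\xi)=0$ for real $\xi$ with $|\xi|^2=2\gamma+2\kappa(s-\kappa)$. Varying $s$ and using analyticity in $\xi$, we get $\hat\rho=0$ for $\gamma>0$. Since $\rho$ is real and bounded, it is independent of time, which is a contradiction. □

**Proposition 5.1.** *Each $\mathcal B_N$ is nowhere dense in $\mathcal V$.*

**Proof.** Suppose not. By Proposition 4.1 and the finiteness of $\kappa$ at Hermite potentials, there is an open $\mathcal O\subset\mathcal B_N$ on which $0<\kappa_0\le\kappa(V)\le\kappa_1$.

For $V\in\mathcal O$, choose a uniformly recurrent $u$ in the orbit closure of a solution of maximal rate. By Lemma 5.2 there are data $(\omega,\xi',\alpha,N')$, from a fixed countable family, such that $\gamma\ge1/N'$ on $\operatorname{supp}\alpha$ and
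$$\sup_{|t_1|\le N'}|I(u(t_0+t_1+\cdot))|\ge1/N'\quad\text{for all }t_0,\tag{5.1}$$
for every $\kappa$ near $\kappa(V)$. Attach to these data a small $\delta$, specified below, and choose a rational $\kappa$ within $\delta/10$ of $\kappa(V)$.

The existence of $u\in\mathcal S_N(V)$ satisfying (5.1) and $\kappa(u)\ge\kappa-\delta/10$ is a closed condition on $V$. The condition $\kappa(V)<\kappa+\delta/10$ is open. By Baire's theorem, both hold on some open set for one choice of the data and of $\kappa$.

Take a compactly supported $V_0$ in that set, and coordinates with $\omega=e_1$. Let $\varepsilon=e^{-\sqrt R}$ and
$$W=\varepsilon\,\big(b(x_1-R)+b(x_1+R)\big)(1+\cos\xi'\cdot x')\,\chi(x'/R^2),$$
where $b,\chi$ are nonnegative even bumps and $\chi=1$ near zero. Then $W\ge0$, and $W\to0$ in the Schwartz topology. Let $u=u_R$ be a solution as above for $V_0+W$. Put $\kappa_-=\kappa-\delta/5$, $\lambda=\kappa+\delta$ and
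$$\Theta=\sup_{t,x}e^{-1.5\kappa(R-x_1)_+}\|u(t)\|_{L^2(B(x,1))}.$$
Uniformly in $R$, we have $|f_0(u)|\lesssim e^{-3\kappa_-|x|}$ and $|W\star\rho|\lesssim\varepsilon\exp(-1.9\kappa\operatorname{dist}(x,\operatorname{supp}W))$.

**Lower bound on $\Theta$.** Along a subsequence, $u_R\to u_\infty\in\mathcal S_N(V_0)$, and $\kappa(u_\infty)<\kappa+\delta/10$. By Lemma 5.1 (3), $(f_0(u_\infty)|h_g)\ne0$ for some $g$ supported in $\mu<\kappa+\delta/5$.

In $(Lu|h_g)$, cut off $h_g$ near $x_1=R$ and integrate by parts in the inner part. Estimating the outer part and the grating directly gives
$$|(f_0(u)|h_g)|\lesssim R^Ce^{(\kappa+\delta/5)R}\,\Theta+o(1).$$
Hence $\Theta\ge e^{-(\kappa+\delta/2)R}$ for large $R$.

**The tail near the grating.** We have $\|e^{\lambda x_1}f(u)\|_Y\lesssim1+\varepsilon R^Ce^{\lambda R}\Theta$. With $v$ as in Lemma 5.1, (3.3) gives
$$\|u-v\|_{L^2(B(x,1))}=o(\Theta)\,e^{-\lambda(x_1-R)}.\tag{5.2}$$
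By that lemma, the spectrum of $v$ lies in $\{|\tau+\kappa^2/2|\le C\delta,\ |\xi'|^2\le C\delta\}$, where $\mu=\kappa+O(\delta)$. Let $\Theta_0=\sup_{t,x'}|v(t,R,x')|$. For $x_0$ on the plane $x_1=R$, Bernstein's inequality yields $|v(t,x_0+x)|\le C\Theta_0e^{-\kappa x_1+C\delta|x_1|}$ and
$$\big|v(t_0+t,x_0+x)-v(t_0,x_0)e^{i\kappa^2t/2-\kappa x_1}\big|\le C\delta^{1/2}\Theta_0(|t|+|x|)e^{-\kappa x_1+C\delta|x_1|}.\tag{5.3}$$
In particular $\Theta\lesssim\Theta_0$. Choose $(t_0,x_0)$ with $|v(t_0,x_0)|\ge\Theta_0/2$. By (5.2), (5.3) and the decay of $u$, we have $|x_0|\lesssim R$, so the cutoff $\chi$ has a negligible effect. Choose $t_1$ as in (5.1).

**The test wave.** Let $h$ be the translate to $(t_0+t_1,x_0)$ of
$$\iint\frac{\bar\alpha(s)\,\beta(\xi-\xi')}{\int b(y)e^{(s-\kappa)y}dy}\,e^{sx_1+i\xi\cdot x'-it(|\xi|^2-s^2)/2}\,ds\,d\xi,$$
where $\xi\in\mathbb R^{n-1}$ and $\beta$ is a narrow bump with $\beta(0)=1$. Its time frequencies exceed $-\kappa_-^2/2$, so $(f(u)|h)=0$ by Lemma 5.1 (1).

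The term $f_0(u)$ and the grating at $x_1=-R$ contribute $O(R^Ce^{-1.2\kappa R})=o(\varepsilon\Theta_0)$. For the grating at $x_1=R$, insert (5.2) and (5.3). The integrals converge because $1.9\kappa$ exceeds $|s-\kappa|+C\delta$. The leading term has modulus
$$c\,\varepsilon\,|v(t_0,x_0)|\,|I(u(t_0+t_1+\cdot))|.$$
The error is at most $(C\delta^{1/2}+o(1))\varepsilon\Theta_0$. Here $c$ and $C$ depend only on $\mathcal O$ and the data. For $\delta$ small this contradicts (5.1). □

We come to the main result.

**Proposition 5.2.** *Let $n\ge5$, and let $\mathcal V$ be the space of real even Schwartz functions or its nonnegative cone. There is a dense $G_\delta$ set $\mathcal G\subset\mathcal V$ such that the following hold for $V\in\mathcal G$.*

*(1) For every $H^1$ solution of (1.1) there are $u_+\in H^1$, $J\ge0$, solutions $Q_j$ of (1.2), velocities $\xi_j$, times $t_k\to\infty$ and mutually diverging centres $x_k^j$ for which (1.3) holds. Moreover*
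$$\|u\|_2^2=\|u_+\|_2^2+\sum_j\|Q_j\|_2^2.$$

*(2) If (1.2) has no solution with $\|Q\|_2\le\|u\|_2$, then $\|u(t)-U(t)u_+\|_{H^1}\to0$ as $t\to\infty$.*

*(3) If $V\ge0$, every $H^1$ solution scatters, and the wave operators are bijections of $H^1$.*

*The corresponding statements hold for negative times.*

**Proof.** Let $\mathcal G=\mathcal V\setminus\bigcup_N\mathcal B_N$. It is a dense $G_\delta$ by Proposition 5.1.

**Part (1).** Let $v$ be a compact solution. After a Galilean transformation, Lemma 3.2 shows that $v$ satisfies the first condition of Definition 3.1 for large $N$. It must then violate the second one for all large $N$. Some limit $v_\infty$ of time translates of $v$ therefore has a density independent of time.

Thus $v_\infty$ solves a linear equation with a static potential which is $O(\langle x\rangle^{-n})$. Its orbit is precompact, so it lies in the pure point subspace. The Hamiltonian has no positive eigenvalues and finitely many others [12]. Hence $v_\infty=\sum_ae^{-iE_at}\psi_a$, a finite sum with distinct $E_a$ and nonzero $\psi_a$. If there were two or more terms, the highest frequency in $|v_\infty|^2$ would give $\psi_{\max}\bar\psi_{\min}=0$, contrary to unique continuation. So $v_\infty$ is a solitary wave.

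Now take a maximal decomposition (2.1). By Proposition 2.1, we can replace it by one whose first profile is a solitary wave, then do the same for the second profile, and so on. Limits of translates of a solitary wave are again solitary waves, so the earlier profiles keep that property. This proves (1.3). The mass identity follows from $U(-t)u(t)\rightharpoonup u_+$.

**Part (2).** In this case the maximal $J$ is zero, so (2.1) holds with $J=0$ along a subsequence of every sequence $t_k\to\infty$.

**Part (3).** The solitary waves in Part (1) have $E\le0$. For $V\ge0$, multiplying (1.2) by $\bar Q$ gives $E>0$. Thus $J=0$ and $u$ scatters. In particular $\|u(t)\|_r\to0$ for $2<r<2n/(n-2)$. Once this decay is known, the proof of [6, Proposition 4.3] gives global Strichartz bounds and the bijectivity of the wave operators, with no further use of monotonicity. □

**Remark 5.1.** When $J\ge1$, we obtain (1.3) only along a sequence of times, since the argument does not exclude compact solutions which have solitary waves in their orbit closure. Being based on Baire's theorem, it also does not decide whether a prescribed potential belongs to $\mathcal G$. The restriction $n\ge5$ enters through (1.4) and Lemmas 4.3 and 4.5.

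## References

[1] S. Agmon, I. Herbst, E. Skibsted, Perturbation of embedded eigenvalues in the generalized N-body problem, Commun. Math. Phys. 122 (1989).

[2] S. Agmon, L. Nirenberg, Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space, Comm. Pure Appl. Math. 20 (1967).

[3] J. Aguilar, J. M. Combes, A class of analytic perturbations for one-body Schrödinger Hamiltonians, Commun. Math. Phys. 22 (1971).

[4] P. Constantin, J.-C. Saut, Local smoothing properties of dispersive equations, J. Amer. Math. Soc. 1 (1988).

[5] T. Duyckaerts, H. Jia, C. Kenig, F. Merle, Soliton resolution along a sequence of times for the focusing energy critical wave equation, Geom. Funct. Anal. 27 (2017).

[6] J. Ginibre, G. Velo, Scattering theory in the energy space for a class of Hartree equations, Contemp. Math. 263 (2000); arXiv:math/9809183.

[7] J. Ginibre, G. Velo, Quadratic Morawetz inequalities and asymptotic completeness in the energy space for nonlinear Schrödinger and Hartree equations, Quart. Appl. Math. 68 (2010).

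[8] C. Kenig, G. Ponce, L. Vega, On unique continuation for nonlinear Schrödinger equations, Comm. Pure Appl. Math. 56 (2003).

[9] Z. Ma, C. Miao, M. Rosenzweig, J. Zheng, Global well-posedness and scattering for mass-critical Hartree equation, arXiv:2609.28454.

[10] C. Miao, G. Xu, L. Zhao, Global well-posedness and scattering for the energy-critical, defocusing Hartree equation for radial data, J. Funct. Anal. 253 (2007).

[11] K. Nakanishi, Energy scattering for Hartree equations, Math. Res. Lett. 6 (1999).

[12] M. Reed, B. Simon, *Methods of Modern Mathematical Physics*, Vols. III and IV, Academic Press.

[13] I. M. Sigal, Non-linear wave and Schrödinger equations I. Instability of periodic and quasiperiodic solutions, Commun. Math. Phys. 153 (1993).

[14] A. Soffer, Soliton dynamics and scattering, Proc. International Congress of Mathematicians, Madrid, 2006.

[15] A. Soffer, X. Wu, Soliton resolution for nonlinear Schrödinger type equations in the radial case, arXiv:2304.04245.

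[16] T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schrödinger equations, Dyn. Partial Differ. Equ. 4 (2007); arXiv:math/0611402.
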